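# Automatic continuity, reconstruction and amenability for orbit full groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ergodic orbit full group of a Polish group action has the automatic continuity property. We also prove that, as an abstract group, it is a complete invariant of orbit equivalence for ergodic measure-preserving actions of arbitrary Polish groups. For the Bernoulli shift of a closed permutation group, it is extremely amenable exactly when the acting group is amenable. These results answer three questions of Carderi and Le Maître. Along the way we show that the compact group $\prod_{n\ge5}\mathrm{Alt}(n)$ has automatic continuity, which answers a question of Rosendal.

## 1. Introduction

Let a Polish group $G$ act in a Borel way on a standard nonatomic probability space $(X,\mu)$, with orbit equivalence relation $\mathcal R_G$. Carderi and Le Maître [CL16] showed that the *orbit full group*
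$$[\mathcal R_G]=\{T\in\mathrm{Aut}(X,\mu): Tx\in Gx\text{ for a.e. }x\}$$
carries a natural Polish group topology. Three basic theorems govern the case where $G$ is countable: automatic continuity (Kittrell–Tsankov), reconstruction (Dye), and extreme amenability (Giordano–Pestov). We extend the first two to all Polish groups. We extend the third under a density hypothesis that cannot be dropped.

### Automatic continuity

A topological group has *automatic continuity* if every homomorphism from it to a separable topological group is continuous.

**Theorem A.** *Every ergodic orbit full group has automatic continuity.*

This answers [CL16, Question 4.9]. The action of $G$ need not preserve $\mu$. Two extreme cases were known: countable equivalence relations [KT10], and the transitive relation, whose full group is $\mathrm{Aut}(X,\mu)$ [BBM13]; see also [Sa19]. In between, [CL16] proved uniqueness of the Polish topology, and automatic continuity was open even for flows. Our proof uses no form of ample generics and does not rely on [BBM13]. It uses the following result.

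**Theorem B.** *The compact group $\prod_{n\ge5}\mathrm{Alt}(n)$ has automatic continuity.*

Rosendal asked whether any infinite compact metrizable group has automatic continuity; see [Ts13]. Products of alternating groups were studied in this connection by Thomas [Th99], for subgroups of small index, and by Thomas and Zapletal [TZ12]. I know of no earlier example.

### Reconstruction

**Theorem C.** *Let Polish groups $G_1,G_2$ act on $(X,\mu)$ by measure-preserving Borel actions with ergodic orbit full groups. Every abstract isomorphism $[\mathcal R_{G_1}]\to[\mathcal R_{G_2}]$ is conjugation by an orbit equivalence.*

An orbit equivalence is an element of $\mathrm{Aut}(X,\mu)$ carrying one relation to the other on a conull set. Theorem C was known for countable groups [Dy63] and for locally compact groups [CL16, Theorem 3.26]. The recent infinite-measure version [Ho25] also assumes local compactness. Whether the theorem extends to any non-locally compact groups is [CL16, Question 3.29].

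### Amenability

For a measure-preserving action, let $[G]_D\le[\mathcal R_G]$ be the group of transformations obtained by cutting and pasting countably many elements of $G$.

**Theorem D.** *Consider an essentially free measure-preserving Borel action of a Polish group $G$ such that $[G]_D$ is dense in $[\mathcal R_G]$. Then*
$$G\text{ is amenable}\iff[\mathcal R_G]\text{ is amenable}\iff[\mathcal R_G]\text{ is extremely amenable}.$$
*The density hypothesis holds for the Bernoulli shift $G\curvearrowright[0,1]^{\mathbb N}$ of every closed subgroup $G\le S_\infty$. Without this hypothesis the first equivalence can fail.*

This was known for countable groups [GP07] and for locally compact groups [CL18], where density always holds. Theorem D answers the question in [CL16, §6.2]: the orbit full group of $\mathrm{Aut}(\mathbb Q,<)\curvearrowright[0,1]^{\mathbb Q}$ is extremely amenable. By Theorem A, every action of this abstract group by homeomorphisms of a nonempty compact metric space therefore has a fixed point.

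## 2. Conventions and quoted results

Sets and transformations are taken modulo null sets where appropriate. A *full group* $\mathbb G\le\mathrm{Aut}(X,\mu)$ is a subgroup closed under countable cutting and pasting. It is complete for the uniform metric $d_u(S,T)=\mu\{x:Sx\ne Tx\}$. We write $\mathbb G_A$ for the subgroup of elements supported in $A$.

The group $\mathbb G$ is *ergodic* if it fixes no nontrivial element of the measure algebra. It then acts transitively on sets of any given measure. Moreover, two disjoint sets of equal measure are exchanged by an involution of $\mathbb G$ fixing all other points.

Fix a compatible right-invariant metric $d_G\le1$ on $G$. Put $|g|=d_G(g,1)$, and define a metric on each orbit by
$$\ell(x,y)=\inf\{|g|:gx=y\}.$$
We use the following results.

**(Q1)** [CL16, Theorem 3.17, Proposition 3.19, Theorem 4.7]. The right-invariant metric
$$d(S,T)=\int\ell(Sx,Tx)\,d\mu(x)\le d_u(S,T)$$
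induces a Polish group topology $\tau$ on $[\mathcal R_G]$, which refines the weak topology. In the ergodic case it is the only Polish group topology. Convergence in an orbit full group refers to $\tau$ unless stated otherwise.

**(Q2)** [KT10, Theorem 3.1], in the generality of [CL16, proof of Theorem 4.7(1)]. Every homomorphism from an ergodic full group to a separable group is $d_u$-continuous.

**(Q3)** [Dy63]; see [CL16, Theorem 3.27]. Every isomorphism between ergodic full groups is conjugation by an element of $\mathrm{Aut}(X,\mu)$.

**(Q4)** [Ke84]; see also [BGMS09]. Let $(Y,\nu)$ be a standard probability space and $D\subseteq Y^2$ a Borel set. If $D$ is null for every probability measure with both marginals $\nu$, then $D$ misses $Y_0^2$ for some conull set $Y_0$.

To prove automatic continuity it suffices to consider Polish targets. Indeed, the topology of a separable group is induced by its continuous homomorphisms to separable metrizable groups, and these have Polish completions.

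Write $g_A\in\mathbb G_A$ for the first return map of $g$ to $A$.

**Lemma 2.1.** *Let $\mathbb G$ be an orbit full group, let $B=A_1\sqcup\dots\sqcup A_r$, and let $g_n\to1$ in $\mathbb G_B$. Then $(g_n)_{A_i}\to1$ for each $i$, and $d_u\big(g_n,\prod_i(g_n)_{A_i}\big)\to0$.*

*Proof.* The maps $g_n$ and $(g_n)_{A_i}$ agree on $A_i\cap g_n^{-1}A_i$. Weak convergence gives $\mu(A_i\setminus g_n^{-1}A_i)\to0$. Both assertions now follow from (Q1). ∎

## 3. Proof of Theorem B

Let $\Pi=\prod_{n\ge5}\mathrm{Alt}(n)$. Let $\Pi_0$ be the dense normal subgroup of elements with finitely many nontrivial coordinates. For a set $J$ of indices, let $\Pi_J$ be the corresponding subproduct.

We need the following fact.

> (∗) There is an integer $k$ such that, if $n\ge5$ and $g\in\mathrm{Alt}(n)$ moves at least $n/10$ points, then every element of $\mathrm{Alt}(n)$ is a product of exactly $k$ conjugates of $g$.

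By [LS01, Theorem 1.1], a nontrivial conjugacy class $C$ of a nonabelian finite simple group $S$ satisfies $C^m=S$ for all $m\ge c\log|S|/\log|C|$, where $c$ is absolute. An even permutation moving $s$ points has at least $s!/(2s^{s/2})$ conjugates in $\mathrm{Alt}(n)$. This gives (∗).

Put $r_n=\lfloor\log_5n\rfloor$, and identify $\{1,\dots,5\}^{r_n}$ with a subset of $\{1,\dots,n\}$. This subset has more than $n/5$ points. Fix a 5-cycle $a$ and an element $b\in\mathrm{Alt}(5)$ not commuting with $a$. For $t\in(0,1)$, define $a_t,b_t\in\Pi$ by letting their $n$-th coordinates act as $a$ and $b$ on factor number $\lceil tr_n\rceil$ of this subset. Then:

- For every $n$, the $n$-th coordinate of $[a_t,b_t]$ moves at least $3n/25$ points.
- If $t\ne t'$, then $[a_t,b_{t'}]\in\Pi_0$.
- If $t\ne t'$, the $n$-th coordinate of $a_t^{-1}a_{t'}$ moves at least $n/5$ points for all large $n$.

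Let $H$ be a Polish group.

**Step 1. A homomorphism $\chi:\Pi\to H$ that is trivial on $\Pi_0$ is trivial.**

Since $H^2$ is second countable and $(0,1)$ is uncountable, there are $t$ and $t_i\ne t$ with $(\chi(a_{t_i}),\chi(b_{t_i}))\to(\chi(a_t),\chi(b_t))$. Hence
$$\chi([a_t,b_t])=\lim_i\chi([a_t,b_{t_i}])=1.$$
By (∗), the element $[a_t,b_t]$ normally generates $\Pi$.

**Step 2. Every homomorphism $\pi:\Pi\to H$ has continuous restriction to $\Pi_0$.**

We use a diagonal argument in the style of [RS07]. If the claim fails, there are an identity neighbourhood $U\subseteq H$ and elements $g_i\in\Pi_0$ with $\pi(g_i)\notin U$ whose sets $I_i$ of nontrivial coordinates are pairwise disjoint. Choose pairwise disjoint sets $J_1,J_2,\dots$, each a union of infinitely many $I_i$.

Take a symmetric identity neighbourhood $U_0$ with $U_0^{8k}\subseteq U$, and put $W=\pi^{-1}(U_0)$. Countably many translates $h_lW$ cover $\Pi$. For some $l$, the set $h_lW$ projects onto $\Pi_{J_l}$. Otherwise, choosing a missed element in each $\Pi_{J_l}$ would give an element of $\Pi$ outside every translate. Put $J=J_l$. Then $W$ itself projects onto $\Pi_J$.

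The projections to $\Pi_J$ of the $a_t$ for two distinct values of $t$ lie in a common translate of $W$. So there is $s\in W^2\cap\Pi_J$ whose $n$-th coordinate moves at least $n/5$ points, for all $n\in J$ outside a finite set $J_0$.

By (∗), every element of $\Pi_{J\setminus J_0}$ is a product of $k$ conjugates of $s$ and $k$ conjugates of $s^{-1}$; use trivial conjugators on $J_0$. All conjugators can be taken in $W$, since only their projections to $\Pi_J$ matter. Hence $\Pi_{J\setminus J_0}\subseteq W^{8k}$. This subproduct contains some $g_i$, a contradiction.

**Step 3. Conclusion.**

Extend $\pi|_{\Pi_0}$ to a continuous homomorphism $\bar\pi:\Pi\to H$. Since $\Pi_0$ is normal, $\pi(g)$ and $\bar\pi(g)$ act in the same way on $\pi(\Pi_0)$ by conjugation. Thus $\chi(g)=\bar\pi(g)^{-1}\pi(g)$ centralizes $\pi(\Pi_0)$, and by density it centralizes $\bar\pi(\Pi)$. It follows that $\chi$ is a homomorphism, trivial on $\Pi_0$. Step 1 gives $\pi=\bar\pi$. ∎

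## 4. A splitting theorem

Theorems A and C both rest on the next result, which replaces the cross-sections available for locally compact groups. Let $K=(\mathbb Z/2)^{\mathbb N}$, with Haar measure $\lambda$.

**Proposition 4.1.** *Let $\mathbb G$ be an ergodic orbit full group whose topology $\tau$ is not the uniform topology. There is an identification $(X,\mu)=(Y\times K,\nu\otimes\lambda)$ under which every translation $(y,z)\mapsto(y,z+k)$ belongs to $\mathbb G$.*

*Proof.* We first show that for every non-null $A$ and every $\varepsilon>0$ there is an involution $s\in\mathbb G$ with support $A$ and $\ell(x,sx)<\varepsilon$ almost everywhere.

By hypothesis, there are $g_n\to1$ whose supports have measure bounded below. Partition $X$ into finitely many sets of measure at most $\mu(A)$. Along a subsequence, one piece meets the supports in measure bounded below. Conjugating by a fixed element that sends this piece into $A$, we may assume that $\mu(A\cap\operatorname{supp}g_n)$ is bounded below.

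By (Q1), for large $n$ the set
$$\{x\in A:g_nx\in A\setminus\{x\},\ \ell(x,g_nx)<\varepsilon\}$$
is non-null. It contains a non-null set $C$ disjoint from $g_nC$. Using $g_n$ on $C$ and $g_n^{-1}$ on $g_nC$ gives a nontrivial involution in $\mathbb G_A$ that moves points by less than $\varepsilon$. Since $A$ was arbitrary, exhaustion gives one with support exactly $A$.

Now fix a complete metric $\rho$ for $\tau$. We construct commuting involutions $f_n$ such that $F_n=\langle f_1,\dots,f_n\rangle\cong(\mathbb Z/2)^n$ acts freely, with a fundamental domain $C_n$. Start with $C_0=X$. Given $F_n$, take an involution $s$ with support $C_n$ and put
$$f_{n+1}=\prod_{f\in F_n}fsf^{-1}.$$
Taking $s$ close enough to $1$ ensures that $\rho(ff_{n+1},f)<2^{-n}$ for all $f\in F_n$. Let $C_{n+1}$ be a fundamental domain for $s$ in $C_n$. Let $z_{n+1}:X\to\mathbb Z/2$ equal $0$ on $F_nC_{n+1}$ and $1$ elsewhere.

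Each $f_n$ flips $z_n$ and preserves every $z_m$ with $m\ne n$. The formula $k\mapsto\lim_nf_1^{k_1}\cdots f_n^{k_n}$ defines a continuous homomorphism $K\to\mathbb G$. Since $K$ is compact, Mackey's point realization theorem realizes it by a Borel action on $X$. For each $k$, the map $z=(z_n)_n$ satisfies $z(k\cdot x)=z(x)+k$ almost everywhere.

Consequently, the Borel injection
$$X\to X\times K,\qquad x\mapsto(z(x)\cdot x,\ z(x))$$
intertwines each $k$, almost everywhere, with translation in the second coordinate. The image of $\mu$ is invariant under these translations, so it has the form $\nu\otimes\lambda$. ∎

After a change on a null set, we may take this identification to be a Borel bijection.

**Lemma 4.2.** *Let $\mathcal R$ be an analytic equivalence relation on $Y\times K$ whose full group contains all the translations. Then, for almost every $z_0$,*
$$(y,z)\,\mathcal R\,(y,z_0)\quad\text{for almost every }(y,z).$$
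*In particular, $\mathrm{id}_Y\times\mathrm{Aut}(K,\lambda)\subseteq[\mathcal R]$.*

*Proof.* For every $k$, we have $(y,z)\,\mathcal R\,(y,z+k)$ almost everywhere. Apply Fubini's theorem and substitute $z_0=z+k$. For $U\in\mathrm{Aut}(K,\lambda)$, both $(y,z)$ and $(y,Uz)$ are then almost surely equivalent to $(y,z_0)$. ∎

## 5. Proof of Theorem A

Let $\mathbb G$ be an ergodic orbit full group, and let $\pi:\mathbb G\to H$ be a homomorphism to a Polish group. If $\tau$ is the uniform topology, (Q2) applies. Assume that it is not.

Supposing $\pi$ discontinuous, we will construct elements $f_n$ and a single element $k$ such that $\pi(f_n)\to1$ but $\pi(kf_nk^{-1})\not\to1$. The element $k$ will be an infinite product whose tails commute with the $f_n$. Related uses of commuting tails appear in [KR07] and [BKS22].

### 5.1. Small symmetric groups

Choose a sequence $(q_j)$ of integers at least $2$ in which every such integer occurs infinitely often. Choose even integers $m_j\ge4$ with $q_jm_j$ strictly increasing.

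By Section 4, we have $X=Y\times Z$ with $Z$ nonatomic and $\mathrm{id}_Y\times\mathrm{Aut}(Z)\subseteq\mathbb G$. We use the model
$$Z=\{0,1\}\times\prod_j(\mathbb Z/q_j\times\mathbb Z/m_j),$$
with the product of the uniform measures. Let $B\subseteq X$ be the half on which the $\{0,1\}$-coordinate is $0$, and write $z_j$ for the $\mathbb Z/q_j$-coordinate. Let $S_j\le\mathbb G_B$ be the copy of $\mathrm{Sym}(q_j)$ that permutes $z_j$ on $B$.

The group $\mathbb G_B$ contains $\prod_j\mathrm{Alt}(q_jm_j)$, acting coordinatewise. This is a direct factor of $\Pi$. Since $m_j$ is even, $S_j$ lies in its $j$-th factor. Theorem B therefore gives:
$$\text{every identity neighbourhood of }H\text{ contains }\pi(S_j)\text{ for all large }j.\tag{5.1}$$

### 5.2. Localizing the discontinuity

For a measurable set $A$, define the subgroup
$$N_A=\{\xi\in H:\ \pi(g_n)\to\xi\text{ for some sequence }g_n\to1\text{ in }\mathbb G_A\}.$$
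This is the characteristic group of $\pi|_{\mathbb G_A}$ in the sense of [RS24]. We have $\pi(g)N_A\pi(g)^{-1}=N_{gA}$. If $g$ is the identity on $A$, then $\pi(g)$ centralizes $N_A$. The groups attached to disjoint sets commute. By (Q2),
$$\text{every identity neighbourhood of }H\text{ contains }N_A\text{ whenever }\mu(A)\text{ is small enough.}\tag{5.2}$$

It suffices to prove that $N_B=\{1\}$. In that case $\pi|_{\mathbb G_B}$ has closed graph, so it is continuous. By conjugation, $\pi|_{\mathbb G_{X\setminus B}}$ is continuous too. Lemma 2.1 and (Q2) then show that $\pi$ is continuous.

**Lemma 5.1.** *If $B=A_1\sqcup\dots\sqcup A_r$, then $N_B$ is the internal direct product of the groups $N_{A_i}$.*

*Proof.* We first prove a claim: if $g_n\to1$ in $\mathbb G_B$ and $\pi(g_n)\to1$, then $\pi((g_n)_A)\to1$ for every $A\subseteq B$.

Fix an identity neighbourhood $W\subseteq H$. By (Q2), there is a non-null $D\subseteq X\setminus B$ with $\pi(\mathbb G_D)\subseteq W$. Partition $A$ into sets $C_1,\dots,C_p$ of measure at most $\mu(D)$. Let $t_i\in\mathbb G$ be an involution that exchanges $C_i$ with a subset of $D$ and fixes all other points. Put
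$$g_n'=(g_n)_{B\setminus A}\prod_i(g_n)_{C_i}.$$
Lemma 2.1 and (Q2) give $\pi(g_n')\to1$. Hence $\pi([g_n',t_i])\to1$ for each $i$. Moreover,
$$[g_n',t_i]=(g_n)_{C_i}\cdot t_i\,(g_n)_{C_i}^{-1}\,t_i,$$
and the second factor belongs to $\mathbb G_D$. Therefore
$$\prod_i(g_n)_{C_i}\in\Big(\prod_i[g_n',t_i]\Big)\mathbb G_D.$$
The uniform distance between the left side and $(g_n)_A$ tends to zero. So $\pi((g_n)_A)\in W^2$ for large $n$, which proves the claim.

Now let $\xi=\lim\pi(g_n)$ with $g_n\to1$ in $\mathbb G_B$. By Lemma 2.1 and (Q2), we may assume that every $g_n$ preserves every $A_i$. On the group of such elements, $g\mapsto g_{A_i}$ is a homomorphism. Apply the claim to $g_n^{-1}g_m$ and $g_ng_m^{-1}$, along arbitrary sequences $n,m\to\infty$. It shows that $\pi((g_n)_{A_i})$ is Cauchy for the two-sided uniformity of $H$, which is complete. Its limit $\xi_i$ lies in $N_{A_i}$, and $\xi=\prod_i\xi_i$.

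Finally, suppose $\prod_i\xi_i=1$, where $\xi_i=\lim_n\pi(g_{n,i})$ and $g_{n,i}\to1$ in $\mathbb G_{A_i}$. The claim applied to $\prod_ig_{n,i}$ gives $\xi_i=1$ for all $i$. ∎

For a finite set $J$ of indices, put $S_J=\prod_{j\in J}S_j$. Call $\xi\in N_B$ *$J$-invariant* if it commutes with $\pi(S_J)$.

**Lemma 5.2.** *If $\xi\in N_B$ is $J$-invariant, there are $h_n\to1$ in $\mathbb G_B$, all commuting with $S_J$, such that $\pi(h_n)\to\xi$.*

*Proof.* Partition $B$ into cells $C_u$ according to the value $u$ of $(z_j)_{j\in J}$. The group $S_J$ permutes the cells transitively, and an element of $S_J$ that preserves a cell is the identity on it. Fix a cell $C$, and choose $s_u\in S_J$ with $s_uC=C_u$.

Let $\xi_C$ be the $N_C$-component of $\xi$. Invariance and uniqueness of components give
$$\xi=\prod_u\pi(s_u)\,\xi_C\,\pi(s_u)^{-1}.$$
Choose $g_n\to1$ in $\mathbb G_C$ with $\pi(g_n)\to\xi_C$, and put $h_n=\prod_us_ug_ns_u^{-1}$. ∎

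### 5.3. The main step

**Lemma 5.3.** *Let $\xi\in N_B$ be $J$-invariant, and let $U\subseteq H$ be an open neighbourhood of $\xi$. There are an arbitrarily large index $j\notin J$, an element $f\in S_j$, and commuting elements $\xi',\theta\in N_B$ such that:*

1. *$\xi'$ is $(J\cup\{j\})$-invariant and belongs to $U$;*
2. *$\theta$ is $J$-invariant, and $\theta\pi(f)\theta^{-1}\in U$.*

*Proof.* Choose an identity neighbourhood $W$ with $\xi W^3\subseteq U$. By (5.2), fix $q\ge2$ such that $N_A\subseteq W$ whenever $\mu(A)\le1/q$. Consider an index $j\notin J$ with $q_j=q$, and put
$$L=N_{B\cap\{z_j=0\}}\subseteq W.$$

By Lemma 5.1, conjugation by $\pi(S_j)$ identifies $N_B$ with $L^q$, with $L$ as the factor of index $0$. Under this identification, $S_j$ permutes the coordinates. Each element of $S_J$ acts by the same automorphism of $L$ in every coordinate.

Write $\xi=(a_0,\dots,a_{q-1})$ and $a=a_0$. Then $a$ is fixed by $S_J$. Let $f\in S_j$ be the cycle $i\mapsto i+1$, and put
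$$\xi'=(a,a,\dots,a),\qquad\theta=(1,a,a^2,\dots,a^{q-1}).$$
These two elements commute and have the required invariance properties.

For $1\le i<q$, let $t_i\in S_j$ be the transposition $(0\ i)$, and put
$$c_i=\xi^{-1}\pi(t_i)\,\xi\,\pi(t_i)^{-1}.$$
This element has coordinate $a_i^{-1}a$ at $i$ and is trivial outside $\{0,i\}$. So $\xi c_1\cdots c_{q-1}$ has coordinate $a$ at every $i\ne0$. The same is true of $\xi'$ and of $\theta\pi(f)\theta^{-1}\pi(f)^{-1}$. Consequently,
$$\xi'\in\xi c_1\cdots c_{q-1}L,\qquad
\theta\pi(f)\theta^{-1}\in\xi c_1\cdots c_{q-1}L\,\pi(f).$$

Now let $j\to\infty$ along the indices with $q_j=q$. Since $\xi$ and $q$ are fixed, (5.1) gives $c_1\cdots c_{q-1}\in W$ and $\pi(f)\in W$ for large $j$. Both displayed elements then lie in $\xi W^3\subseteq U$. ∎

### 5.4. Conclusion

Suppose $\xi_0\in N_B\setminus\{1\}$. Choose an open neighbourhood $O$ of $\xi_0$ with $1\notin\overline O$, and a complete metric $\rho$ for $\tau$.

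Starting from $J_0=\varnothing$ and $k_0=1$, we construct finite sets $J_n$, elements $k_n\in\mathbb G_B$, and $J_n$-invariant elements $\xi_n$ such that
$$\xi_n\in U_n:=\pi(k_n)^{-1}O\,\pi(k_n).$$

Given stage $n$, apply Lemma 5.3 to $\xi_n$, $J_n$ and $U_n$. It gives an index $j_n\ge n$, an element $f_n\in S_{j_n}$, and elements $\xi_{n+1}:=\xi'$ and $\theta$. Since $\theta$ commutes with $\xi_{n+1}$, both $\theta\xi_{n+1}\theta^{-1}$ and $\theta\pi(f_n)\theta^{-1}$ lie in the open set $U_n$.

Apply Lemma 5.2 to $\theta$. It gives $h_n\in\mathbb G_B$, commuting with $S_{J_n}$, such that
$$\rho(k_nh_n,k_n)<2^{-n},\qquad
\pi(h_n)\xi_{n+1}\pi(h_n)^{-1}\in U_n,\qquad
\pi(h_nf_nh_n^{-1})\in U_n.$$
Put $k_{n+1}=k_nh_n$ and $J_{n+1}=J_n\cup\{j_n\}$. The second condition continues the induction. The third says that $\pi(k_{n+1}f_nk_{n+1}^{-1})\in O$.

The sequence $(k_n)$ converges to some $k\in\mathbb G$. For $m>n$, the element $h_m$ commutes with $f_n$. Hence $kf_nk^{-1}=k_{n+1}f_nk_{n+1}^{-1}$, and
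$$\pi(k)\pi(f_n)\pi(k)^{-1}\in O\qquad\text{for every }n.$$
But $\pi(f_n)\to1$ by (5.1). This contradicts $1\notin\overline O$. Thus $N_B=\{1\}$, and Theorem A follows. ∎

## 6. Proof of Theorem C

Stabilizers $G_x$ of Borel actions of Polish groups are closed [Kec95, Theorem 9.17]. We recall the proof of the following standard fact.

**Lemma 6.1.** *The orbit equivalence relation of a Borel action of a Polish group is Borel on some conull Borel set.*

*Proof.* For open $U\subseteq G$, the set $\{x:G_x\cap U\ne\varnothing\}$ is analytic. So $x\mapsto G_x$ is a $\mu$-measurable map into the Effros Borel space, and it is Borel on a conull Borel set $X_1$.

Let $s$ be a Borel selector for the nonempty closed subsets of $G$. The map $(x,g)\mapsto(x,gx)$ is injective on the Borel set $\{(x,g)\in X_1\times G:g=s(gG_x)\}$. Its image is $\mathcal R_G\cap(X_1\times X)$, which is Borel by the Lusin–Souslin theorem. ∎

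Write $\mathcal R_i=\mathcal R_{G_i}$. By (Q3), we may assume that $[\mathcal R_1]=[\mathcal R_2]=:\mathbb G$. We must show that the two relations agree on a conull set. By (Q1), both actions induce the same topology $\tau$ on $\mathbb G$.

### Case 1: $\tau$ is not the uniform topology

Write $X=Y\times K$ as in Proposition 4.1. Apply Lemmas 4.2 and 6.1 to both relations, and restrict them to a suitable slice $Y\times\{z_0\}$. After discarding a null subset of $Y$, we obtain Borel equivalence relations $\mathcal S_1,\mathcal S_2$ on $Y$ such that, on a conull subset of $X$,
$$(y,z)\,\mathcal R_i\,(y',z')\iff y\,\mathcal S_i\,y'.$$

Put $D=\mathcal S_1\setminus\mathcal S_2$. Suppose that a probability measure $\gamma$ on $Y^2$ with both marginals $\nu$ satisfies $\gamma(D)>0$. Since $D$ is symmetric, we may take $\gamma$ symmetric. The two marginals of $\gamma|_D$ then equal some $\nu_1\le\nu$. Add the measure $\nu-\nu_1$, placed on the diagonal, to $\gamma|_D$. The resulting measure $\gamma'$ has marginals $\nu$, is concentrated on $\mathcal S_1$, and gives $D$ positive mass.

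On $(Y^2\times K,\gamma'\otimes\lambda)$, each of the two projections $p_1,p_2$ to $Y$ has law $\nu$ and nonatomic conditional measures. By Rokhlin's theorem on measurable partitions, there are isomorphisms
$$\Phi_i:(Y^2\times K,\gamma'\otimes\lambda)\to(Y\times K,\nu\otimes\lambda)$$
with first coordinate $p_i$. Put $T=\Phi_2\Phi_1^{-1}\in\mathrm{Aut}(X,\mu)$. The pair of $Y$-coordinates of $(x,Tx)$ has law $\gamma'$. Therefore $T\in[\mathcal R_1]\setminus[\mathcal R_2]$, a contradiction.

By (Q4), we have $\mathcal S_1\subseteq\mathcal S_2$ on a conull set. The reverse inclusion follows by symmetry.

### Case 2: $\tau$ is the uniform topology

Write $G=G_1$, and choose a countable dense subgroup $\Gamma\le G$. Since $G_x$ is closed, it is open exactly when it contains $\Gamma\cap V$ for some basic open identity neighbourhood $V$. Thus
$$X_o=\{x:G_x\text{ is open}\}$$
is a $G$-invariant Borel set. By ergodicity it is null or conull.

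Suppose it is null, and let $V$ be a symmetric open identity neighbourhood. By exhaustion, choose an involution $T$ with $Tx\in(\Gamma\cap V^2)x$ that cannot be extended, with this property, to a larger support. Let $A$ be its fixed set. After removing a null set, no two distinct points of $A$ are related by an element of $\Gamma\cap V^2$.

For almost every $x\in A$, let $\gamma_x$ be the first element of $\Gamma\cap V$ that moves $x$. The map $x\mapsto\gamma_xx$ is injective on $A$, preserves measure, and has image disjoint from $A$. So $\mu(A)\le1/2$. Hence
$$d_u(T,1)\ge\tfrac12,\qquad d(T,1)\le\sup_{g\in V^2}|g|.$$
Letting $V$ shrink contradicts the assumption on $\tau$.

So $X_o$ is conull, and $Gx=\Gamma x$ for $x\in X_o$. Each element of the countable group $\Gamma$ acts as an element of $[\mathcal R_2]$. Thus $G_1x\subseteq G_2x$ for almost every $x$. The reverse inclusion follows by symmetry. ∎

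## 7. Proof of Theorem D

A Polish group is *amenable* if there is a left-invariant mean on the bounded functions that are uniformly continuous for a compatible right-invariant metric. It is *extremely amenable* if every continuous action on a nonempty compact space has a fixed point. Extreme amenability implies amenability. We use two further results.

**(Q5)** [ST18]. Let $G$ be amenable, $E\subseteq G$ finite, $V$ an identity neighbourhood, and $\eta>0$. There is a finite nonempty set $\Phi\subseteq G$ with the following property. For each $g\in E$ there are $\Phi_g\subseteq\Phi$ with $|\Phi\setminus\Phi_g|\le\eta|\Phi|$, and an injection $\psi_g:\Phi_g\to\Phi$ with $\psi_g(\varphi)\in Vg\varphi$.

**(Q6)** (Glasner, Furstenberg–Weiss; see [GP07].) For a compact metrizable group $C$, the group $L^0([0,1],C)$ is extremely amenable. Hence the full group of a measure-preserving equivalence relation on $(X,\mu)$ with finite classes is extremely amenable for $d_u$. Indeed, it is a product of groups $L^0([0,1],\mathrm{Sym}(n))$.

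### 7.1. From the full group to $G$

By essential freeness, write $Tx=c(T,x)x$ for $T\in[\mathcal R_G]$. For a bounded $d_G$-uniformly continuous function $F$ on $G$, put
$$\widetilde F(T)=\int F(c(T,x))\,d\mu(x).$$
This function is $d$-uniformly continuous. Since $c(gT,x)=g\,c(T,x)$, composing $F\mapsto\widetilde F$ with an invariant mean for $[\mathcal R_G]$ gives an invariant mean for $G$.

### 7.2. From $G$ to the full group

We adapt the exhaustion method of Connes, Feldman and Weiss [CFW81]. The sets in (Q5) are almost invariant only after a small perturbation, so we must also modify the transformations at each step.

**Lemma 7.1.** *Suppose that $G$ is amenable and acts essentially freely, preserving $\mu$. Let $T_1,\dots,T_r\in[G]_D$ preserve a non-null set $C$, and let $\varepsilon>0$. There are a non-null $P\subseteq C$ and elements $T_i'\in[G]_D$, equal to $T_i$ off $C$, such that:*

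1. *the group $\langle T_1',\dots,T_r'\rangle$ preserves $P$ and has finite orbits on it;*
2. *$d_u(T_i,T_i')\le2\mu(P)$ and $d(T_i,T_i')\le2\varepsilon\mu(P)$ for each $i$.*

*Proof.* Choose $\eta>0$ with $6r\eta<\varepsilon\mu(C)$. Choose a finite set $E\subseteq G$ and, for each $i$, disjoint sets $A_{i,g}\subseteq C$ for $g\in E$, such that $T_i=g$ on $A_{i,g}$ and these sets cover $C$ up to measure $\eta$. For fixed $i$, the sets $B_{i,g}=gA_{i,g}$ are disjoint subsets of $C$.

The map $G\to\mathrm{Aut}(X,\mu)$ is weakly continuous. So there is an identity neighbourhood $V$ such that $|v|<\eta$ and $\mu(B_{i,g}\setminus v^{-1}B_{i,g})<\eta/|E|$ for all $v\in V$ and all $i,g$. Take $\Phi$, $\Phi_g$ and $\psi_g$ from (Q5).

For $y\in X$, let $\Phi(y)=\{\varphi\in\Phi:\varphi y\in C\}$. Call $\varphi\in\Phi(y)$ *$i$-good* if, for some necessarily unique $g\in E$,
$$\varphi y\in A_{i,g},\qquad\varphi\in\Phi_g,\qquad\psi_g(\varphi)y\in B_{i,g}.$$
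Since the $B_{i,g}$ are disjoint, $\varphi\mapsto\psi_g(\varphi)$ is injective on the $i$-good elements. Extend it to a permutation $\sigma_{i,y}$ of $\Phi(y)$ by a fixed rule.

Imposed in turn, each of the three conditions discards at most $\eta|\Phi|$ elements on average over $y$. The average size of $\Phi(y)$ is $\mu(C)|\Phi|$. So, on a non-null set of $y$, the number of pairs $(i,\varphi)$ with $\varphi\in\Phi(y)$ not $i$-good is less than $\varepsilon|\Phi(y)|/2$.

Pass to a non-null subset $D$ on which $\Phi(y)=\Phi'$ and $\sigma_{i,y}=\sigma_i$ are constant. By freeness, we may shrink $D$ so that the sets $\varphi D$ are pairwise disjoint. Put
$$P=\bigsqcup_{\varphi\in\Phi'}\varphi D,\qquad R_i(\varphi y)=\sigma_i(\varphi)y\quad(y\in D).$$
The bijections $R_i$ of $P$ generate a finite group. At $i$-good points, $\ell(T_ix,R_ix)<\eta<\varepsilon/2$. Thus
$$\int_P\ell(T_ix,R_ix)\,d\mu(x)\le\varepsilon\mu(P).$$

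The measure-preserving partial bijection $R_iT_i^{-1}:T_iP\to P$ splits $T_iP\cup P$ into cycles, bi-infinite paths and finite paths. One-sided infinite paths form a null set, because $\mu$ is finite. Close each finite path by sending its last point to its first. This gives $Q_i\in[G]_D$, supported in $T_iP\cup P\subseteq C$. The triangle inequality along the paths gives $d(Q_i,1)\le2\varepsilon\mu(P)$.

The elements $T_i'=Q_iT_i$ agree with $R_i$ on $P$ and have the stated properties. ∎

Fix a finite tuple $(T_i)$ in $[G]_D$ and $\varepsilon>0$. Apply Lemma 7.1 repeatedly, taking for $C$ the complement of the sets $P$ already constructed. At countable limit ordinals, take the $d_u$-limit of the tuples. This limit exists in $[G]_D$ by condition 2, since the sets $P$ are disjoint. The process exhausts $X$ at a countable ordinal. It produces a tuple $(T_i')$ that generates a group with finite orbits and satisfies $d(T_i,T_i')\le2\varepsilon$.

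If $[G]_D$ is dense, every finite tuple in $[\mathcal R_G]$ admits arbitrarily close approximations of this kind. Let $[\mathcal R_G]$ act continuously on a nonempty compact space. By (Q6), each approximating tuple $(T_i')$ has a common fixed point $p$. Then $T_ip=T_i(T_i')^{-1}p$, and $T_i(T_i')^{-1}$ is close to $1$. A cluster point of these points $p$, as the tuple grows and the error tends to zero, is fixed by $[\mathcal R_G]$. This proves the equivalences in Theorem D.

### 7.3. Bernoulli shifts

Let $G\le S_\infty$ be closed. Its shift on $[0,1]^{\mathbb N}$ is free on the conull invariant set of injective sequences. Fix an open subgroup $V\le G$. Let $\mathcal I$ be the $\sigma$-algebra of sets that are invariant, modulo null sets, under each element of $V$.

**Claim.** Every set in $\mathcal I$ agrees almost everywhere with a strictly $V$-invariant Borel set.

Let $L\subseteq\mathbb N$ be the union of the finite $V$-orbits, and let $f\in L^2$ be $V$-invariant. Approximate $f$ within $\varepsilon$ by a function $f_0$ of finitely many coordinates $F_1\cup F_2$, where $F_1\subseteq L$ and $F_2\cap L=\varnothing$.

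The pointwise stabilizer of $F_1$ has finite index in $V$, so its orbits through points of $F_2$ are infinite. By Neumann's separation lemma, it contains an element $v$ with $vF_2\cap F_2=\varnothing$. The conditional expectation of $vf_0$ on the coordinates $F_1\cup F_2$ depends only on $F_1$, and it is within $2\varepsilon$ of $f$. Hence $f$ depends only on the coordinates in $L$.

The image of $V$ in $\mathrm{Sym}(L)$ has compact closure, and this closure still fixes $f$ in $L^2$. Averaging over it gives a strictly invariant version of $f$. This proves the claim.

Now let $T\in[\mathcal R_G]$. Choose a countable partition $(A_j)$ of $X$ and elements $g_j\in G$ such that $Tx\in Vg_jx$ on $A_j$. The map $Tg_j^{-1}:g_jA_j\to TA_j$ preserves measure and moves points within their $V$-orbits. By the claim, $g_jA_j$ and $TA_j$ have the same conditional measure over $\mathcal I$.

Two sets with the same conditional measure over the invariant algebra of a full group are carried to one another by that group [Dy59]. So there is $U_j\in[V]_D$ with $U_jg_jA_j=TA_j$. The transformation $T'$ equal to $U_jg_j$ on each $A_j$ belongs to $[G]_D$, and $T'x\in V\,Tx$ almost everywhere. Open subgroups form a basis at the identity of $G$, so $[G]_D$ is dense in $[\mathcal R_G]$.

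### 7.4. The density hypothesis cannot be dropped

Let $\Gamma=\mathbb F_2$ act freely on a standard probability space $(\Theta,m)$, preserving $m$. Let $p$ be a fully supported probability measure on $\Gamma$ with a unique maximum, at the identity. Take independent variables $\theta\sim m$, $\gamma_n\sim p$, and $t_n$ uniform in $[0,1]$.

Let $\mu$ be the law of $x=(\gamma_n\theta,t_n)_{n\ge0}$. The amenable group $G=S_\infty$ permutes the coordinates, preserving $\mu$ and acting essentially freely. Almost surely $x$ determines all the variables, since $\theta$ is its most frequent first coordinate.

Put $u(x)=\gamma_0\theta$. For $T\in[\mathcal R_G]$, define $c(T,x)\in\Gamma$ by $u(Tx)=c(T,x)u(x)$. The function $u$ is invariant under the open stabilizer of $0$. Hence $T\mapsto\int F(c(T,x))\,d\mu(x)$ is $d$-uniformly continuous for every $F\in\ell^\infty(\Gamma)$.

For $s\in\Gamma$, put $a=\gamma_0^{-1}s\gamma_0$. Almost surely every element of $\Gamma$ occurs infinitely often in $(\gamma_n)$. Matching occurrences in order gives a permutation $\sigma$ of $\mathbb N$ with $\gamma_{\sigma(n)}=\gamma_na$. Define
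$$T_s:(\theta,(\gamma_n),(t_n))\mapsto(a\theta,(\gamma_n),(t_{\sigma(n)})).$$
This is a measure-preserving bijection, and it sends $(x_n)$ to $(x_{\sigma(n)})$. So $T_s\in[\mathcal R_G]$. Moreover $u(T_sx)=s\,u(x)$, which gives $c(T_sT,x)=s\,c(T,x)$.

As in §7.1, an invariant mean for $[\mathcal R_G]$ would give one for $\mathbb F_2$. Thus $[\mathcal R_G]$ is not amenable. This completes the proof of Theorem D. ∎
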